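\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Con}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}

\title[Density of almost everywhere nonuniform hyperbolicity]{The density of almost everywhere nonuniform hyperbolicity in conservative diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed manifold of dimension at least two, the diffeomorphisms with no zero Lyapunov exponent almost everywhere are $C^1$ dense, both among volume-preserving and among symplectic diffeomorphisms. The approximating map can be taken $C^\infty$ if one gives up a set of arbitrarily small volume. Moreover, for some $\alpha>0$, every conservative $C^2$ diffeomorphism is a $C^{1+\alpha}$ limit of conservative diffeomorphisms with simple Lyapunov spectrum almost everywhere. For surfaces and for symplectic maps, this gives the conclusion of Pesin's conjecture, with full volume, in a topology finer than $C^1$.
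\end{abstract}

\maketitle

\section{Introduction}

Every closed manifold of dimension at least two carries a smooth volume-preserving diffeomorphism with no zero Lyapunov exponent almost everywhere \cite{DP}. Much less is known about how many diffeomorphisms behave in this way. The guiding question is the following.

\begin{Con}[Pesin \cite{P}]
For $r>1$, the volume-preserving $C^r$ diffeomorphisms with no zero exponent on some set of positive volume are dense in the $C^r$ topology.
\end{Con}

Liang and Yang \cite{LY} proved that these maps are dense in the $C^1$ topology. When there is no dominated splitting, their hyperbolic set is the orbit of a small disk, with no lower bound on its volume. For symplectic maps they obtain only some nonzero exponent. The results in finer topologies concern special regions: surface maps with a non-hyperbolic periodic point \cite{BT}, the identity in dimension at least five \cite{CHY}, certain partially hyperbolic symplectic maps with two-dimensional center \cite{Ma}, and the standard map at large parameters \cite{OAI,Sl}.

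Let $M$ be a closed connected manifold of dimension $d\ge2$, with a smooth volume or a symplectic form, and let $m$ be the normalized volume. We call a diffeomorphism \emph{conservative} if it preserves the given structure, and write $\D^r$ for the conservative $C^r$ diffeomorphisms. The first two theorems hold in both settings.

\begin{Thm}\label{Main}
Let $f\in\D^1$ and $\varepsilon>0$. Arbitrarily $C^1$ close to $f$ there are
\begin{enumerate}
\item[(a)] a map in $\D^1$ with no zero Lyapunov exponent almost everywhere;
\item[(b)] a map in $\D^\infty$ with no zero Lyapunov exponent on a set of volume greater than $1-\varepsilon$.
\end{enumerate}
\end{Thm}

Part (b) contains both theorems of \cite{LY}, for every $r$. Density cannot be improved to genericity: a $C^1$ generic volume-preserving map without a dominated splitting has all exponents zero almost everywhere \cite{B,ACW}. Nor can (a) hold in very fine topologies, because of invariant tori \cite{CS,X}. One can nevertheless go beyond the $C^1$ topology. The Lyapunov spectrum at a point is \emph{simple} if it consists of $d$ distinct exponents.

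\begin{Thm}\label{Holder}
There is $\alpha>0$, depending only on $d$, with the following properties.
\begin{enumerate}
\item[(a)] Every $f\in\D^2$ is a $C^{1+\alpha}$ limit of maps in $\D^{1+\alpha}$ with simple spectrum almost everywhere.
\item[(b)] For each $\varepsilon>0$, every $f\in\D^\infty$ is a $C^{1+\alpha}$ limit of maps in $\D^\infty$ with simple spectrum on a set of volume greater than $1-\varepsilon$.
\end{enumerate}
\end{Thm}

On surfaces and for symplectic maps the exponents come in pairs $\pm\lambda$. Together with Pesin's entropy formula this gives:

\begin{Cor}
Every $f\in\D^2$ is a $C^{1+\alpha}$ limit of conservative maps of positive metric entropy. If $d=2$, or in the symplectic setting, these maps can be chosen with no zero exponent almost everywhere.
\end{Cor}

These results stop short of the full conjecture. The number $\alpha$ is small, and $f$ is assumed smoother than the topology. For volume-preserving maps with $d\ge3$, Theorem \ref{Holder} allows one zero exponent, which we can remove only by a $C^1$ perturbation. We prove nothing about ergodicity.

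The idea of the proof is to compose $f$ with independent random diffeomorphisms supported in tiny cubes. Until an orbit revisits a cube, it sees new noise at each step. Such noise separates the exponents and prevents cancellation between consecutive blocks of derivatives. The difficulty is recurrence. Proposition \ref{Rec} shows that a H\"older small perturbation excludes recurrence for a time polynomial in the size of the cubes. Proposition \ref{Smooth} treats $C^\infty$ noise, which cannot exclude recurrence: we show instead that recurrent stretches of orbit carry little growth.

Several ingredients have precedents. Probabilistic constructions of $C^1$ perturbations appear in \cite{B2,ACW}, and recurrence under random perturbations is studied in \cite{KH}. That absolutely continuous noise prevents cancellation goes back to \cite{LeY}. Lemma \ref{Matrices}(b) is a variant of the gap estimates of \cite{AFGQ,BDQ}, proved here by an argument of Furstenberg \cite{F}. The coding in Proposition \ref{Smooth} is in the spirit of \cite{OW} and is combined with Yomdin's lemma \cite{Y}. Summing mean cancellations over time scales is also the strategy of \cite{OAI,Sl}.

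\section{Preliminary}

\subsection{Exponents and cancellations}
By the theorems of Moser and Darboux, there are finitely many disjoint open sets, each relatively compact in a chart where the structure is standard, such that the complement $\Gamma$ of their union lies in finitely many hypersurfaces. Cubes, vectors and derivatives are read in these charts. Derivatives then take values in $G=\{|\det|=1\}$ or $G=Sp(d,\R)$. Constants $C,c>0$ depend only on $M$ and on a bound $L\geq2$ for the Lipschitz constants of the maps involved. Constants $C_r$ may also depend on $r$.

For $A\in G$ with singular values $\sigma_1\ge\dots\ge\sigma_d$, put $a_j(A)=\log\|\wedge^jA\|$ and $a=a_1+\dots+a_{d-1}$. Then
\[
a(AB)\le a(A)+a(B),\qquad a(A^{-1})=a(A),\qquad 0\le a_1\le a\le d^2a_1.
\]
Along an orbit $x_i=g^i(x_0)$, write $a(i,j)=a(Dg^{j-i}(x_i))$, and likewise $a_1(i,j)$. The \emph{cancellation} at time $u$ is
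\[
\Delta(u,v)=a(0,u)+a(u,v)-a(0,v)\in[0,2a(u,v)],\qquad 0\le u\le v.
\]
The symbols $\PP$ and $\E$ refer to $x_0$ distributed by $m$, and also to $g$ when $g$ is random. Put $\Lambda^n=\frac1n\E\,a(0,n)$ and $\Lambda^\infty=\lim\Lambda^n=\inf\Lambda^n$. If $k$ divides $n$, then
\begin{equation}\label{tele}
n(\Lambda^k-\Lambda^n)=\sum_{0<i<n/k}\E\,\Delta(ik,ik+k).
\end{equation}

Let $\lambda_1\ge\dots\ge\lambda_d$ be the exponents of a fixed $g$, and let $\lambda_j^n=\frac1n\log\sigma_j(Dg^n)$. By subadditivity, $\frac1na_j(Dg^n)-\lambda_1-\dots-\lambda_j$ has nonnegative integral over every invariant set. The integrals over $M$ add up to $\Lambda^n-\Lambda^\infty$. Hence, for every invariant set $Z$,
\begin{equation}\label{compare}
\Big|\int_Z(\lambda_j^n-\lambda_j)\,dm\Big|\le\Lambda^n-\Lambda^\infty .
\end{equation}

\subsection{Random matrices}
Fix a basis $Y_1,\dots,Y_q$ of the Lie algebra of $G$ made of rank one matrices of square zero. For small $\theta>0$ let
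\[
R_\theta=\prod_{l=1}^q(I+\theta\tau_lY_l),\qquad \tau\text{ uniform in }[-1,1]^q.
\]
The law of $R_\theta$ has Haar density comparable to $\theta^{-q}$ on a set lying between the balls of radii $c\theta$ and $C\theta$ about $I$.

\begin{Lem}\label{Matrices}
\begin{enumerate}
\item[(a)] For $A,B\in G$ and $y>0$,
\[
\PP\big(a(A)+a(B)-a(BR_\theta A)>y\big)\le C\theta^{-q}e^{-cy}.
\]
\item[(b)] Let $\Pi=B_kR_k\cdots B_1R_1B_0$, where $B_i\in G$ and the $R_i$ are independent copies of $R_\theta$. The probability that $\log(\sigma_j/\sigma_{j+1})(\Pi)\ge c\theta^2k$ for all $j<d$ tends to $1$ as $\theta^2k\to\infty$, uniformly in the $B_i$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $O$ be $SO(d)$ or $U(d/2)$. Order the basis of $\R^d$ so that the diagonal factor of the Cartan decomposition has decreasing entries.

(a) Let $P(R)$ be the squared Hilbert--Schmidt norm of $\wedge^j(BRA)$, divided by $\|\wedge^jA\|^2\|\wedge^jB\|^2$. By the Cartan decomposition, $\max_OP\ge1$. Polynomials of degree at most $2d$ on the identity component of $G$ form a finite-dimensional space, and are determined by their values near $I$. So the polynomial $\tau\mapsto P(\prod(I+\tau_lY_l))$ has bounded degree and maximum at least $c$ on $[-1,1]^q$. By the Remez inequality \cite{BG}, it is smaller than $\epsilon$ on a set of measure at most $C\epsilon^c$. Restrict to $[-\theta,\theta]^q$ and sum over $j$.

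(b) Fix $j$. Let $V^-\subset V^+$ be the image, under an independent Haar random element of $O$, of the spans of the first $j-1$ and $j+1$ basis vectors. Transport this flag along the product. At each step its stabilizer contains a copy of $SL(2,\R)$, conjugate by $O$ to a fixed one, acting in the standard way on $V^+/V^-$. Let $S$ be uniform in $\{I,U_+,U_-\}$, where $U_\pm$ are the elementary unipotents of this copy with entry $1/p$, and $p$ is an integer comparable to $1/\theta$.

With suitable constants, the law of $R_\theta$ dominates $c$ times the law of $R_{c\theta}S$. So we may generate $R_i$ by tossing a coin of bias $c$ and, on success, setting $R_i=R_i'S_i$ with independent factors. The flags do not depend on the $S_i$. Condition on everything except the $S_i$. The map induced by $\Pi$ on $V^+/V^-$, normalized to have determinant $\pm1$, is then $D=D_lS_l\cdots D_1S_1D_0$ with fixed $D_i$. The number $l$ of successes exceeds $ck/2$ with probability tending to $1$.

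Consider the unitary representation $\pi(D)\psi(e)=|D^{-1}e|^{-1}\psi(D^{-1}e)$ on $L^2(\R P^1)$. The matrices $U_\pm^p$ have no common invariant probability on $\R P^1$, so one of them moves any given unit vector $\psi$ by at least $c$. One of $U_\pm$ then moves it by $c/p$, whence $\|\E\,\pi(S)\|\le1-c\theta^2$. It follows that
\[
\E\|D\|^{-1}\le\E\langle\pi(D)1,1\rangle\le(1-c\theta^2)^l .
\]
Thus $\log\|D\|\ge c\theta^2k$ with probability tending to $1$.

Let $J^\pm$ be the Jacobians of $\Pi$ on $V^\pm$. Some subspace between $V^-$ and $V^+$ has Jacobian $(J^-J^+)^{1/2}\|D\|$. Therefore
\[
\frac{\sigma_j}{\sigma_{j+1}}(\Pi)\ge\|D\|^2\,\frac{J^-}{\|\wedge^{j-1}\Pi\|}\,\frac{J^+}{\|\wedge^{j+1}\Pi\|}.
\]
The initial flag is independent of $\Pi$. By the Cartan decomposition, each of the last two factors is at least the modulus of a leading principal minor of a Haar random element of $O$. Such a minor is almost surely nonzero and has a fixed law, so (b) follows.
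\end{proof}

\subsection{Random diffeomorphisms}
Fix a small constant $c_0>0$, and take parameters
\[
\gamma\le w\le c_0,\qquad 0\le\theta\gamma\le c_0s,\qquad 0<s\le c_0w^2\gamma.
\]
A \emph{cell} is a cube of the grid of side $\gamma$ that does not meet $\Gamma$. Its \emph{core} consists of its points at distance at least $w\gamma$ from its boundary. The complement of the cores has volume $O(w)$.

For $\xi=(t,\tau)\in[-1,1]^{d+q}$ there is a smooth conservative map $h_\xi$, supported in the interiors of the cells, which on the core of a cell with center $o$ is
\[
y\mapsto z=o+R(y-o)+st,\qquad R=\prod(I+\theta\tau_lY_l).
\]
Indeed, each shear and each translation is the time one map of a Hamiltonian field; in the volume setting the field is Hamiltonian in a family of parallel planes. Cut off the Hamiltonians, which have size $O(s\gamma)$, at scale $w\gamma$, and compose.

The \emph{noise} $h$ with these parameters equals $h_{\xi_Q}$ on each cell $Q$, where the $\xi_Q$ are independent and uniform. By rescaling,
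\begin{equation}\label{size}
\|h-\id\|_{C^r}\le C_r\,sw^{-1}(w\gamma)^{-r}\qquad\text{for all real }r\ge0 .
\end{equation}
For $y$ in a core we have $|(R-I)(y-o)|\le s/2$. Writing $\mathrm{Unif}$ for the uniform law, we get
\begin{equation}\label{law}
2^{-d}\,\mathrm{Unif}\big(y+[-\tfrac s2,\tfrac s2]^d\big)\otimes\mathrm{law}(R_\theta)
\le\mathrm{law}(z,R)\le
2^{d}\,\mathrm{Unif}\big(y+[-2s,2s]^d\big)\otimes\mathrm{law}(R_\theta).
\end{equation}

Let $g=\Phi h\Psi$, where $\Phi,\Psi\in\D^1$ are independent of $h$. The associated \emph{chain} is $x_{i+1}=\Phi h_{\xi_i}\Psi(x_i)$, with independent uniform $\xi_i$ and with $x_0$ distributed by $m$. Each $x_i$ has law $m$. A time $u$ of an orbit of $g$ is \emph{fresh} in an interval if $\Psi x_u$ lies in the core of a cell that contains $\Psi x_i$ for no other time $i$ of that interval.

\begin{Lem}\label{Fresh}
\begin{enumerate}
\item[(a)] The orbit of $g$ and the chain can be coupled so that their first $p$ steps, with derivatives, agree whenever no two of $\Psi x_0,\dots,\Psi x_{p-1}$ lie in the same cell.
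\item[(b)] Suppose $\theta>0$, and let $J\subset[0,v)$ be a set of times. The maximum of $\Delta(u,v)$ over the $u\in J$ that are fresh in $[0,v)$, taken to be $0$ if there are none, has expectation at most $C\log(|J|/\theta)$. The same holds for the chain, with ``fresh'' meaning that $\Psi x_u$ lies in a core.
\item[(c)] $\PP\big(0\text{ is fresh in }[0,p),\ d(x_p,x_0)\le\rho\big)\le C(\rho/s)^d$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (a), reveal each $\xi_Q$ at the first visit to $Q$.

For (b), fix $u$. The events that $u$ is the time of the first visit to $Q$ are disjoint for different $Q$, and each is independent of $\xi_Q$. Condition on one of them and on everything except $\xi_Q$. Let $\tilde g$ be $g$ with the cell $Q$ switched off. If $u$ is fresh, then $Dg^v(x_0)=B(z)RA$, where $A$ is fixed and $B(z)=D(\tilde g^{v-u-1}\Phi)(z)$. By \eqref{law} and Lemma \ref{Matrices}(a), the probability that $u$ is fresh and $\Delta(u,v)>y$ is at most $C\theta^{-q}e^{-cy}$. Sum over $u$ and integrate in $y$. The proof for the chain is the same.

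In (c) we have $x_p=\tilde g^{p-1}\Phi(z)$. The point $z$ has density at most $s^{-d}$, and $\tilde g^{p-1}\Phi$ preserves volume.
\end{proof}

\subsection{Two lemmas on smooth maps}
Let $K$ be large and let $\|F\|_{C^2}\le2K$. For points $x_0,\dots,x_p$ with $p\le K$, put $A_{i,j}=DF(x_{j-1})\cdots DF(x_i)$. Call the sequence \emph{tame} for $F$ if all $\|A_{i,j}\|\le CK$ and all $d(x_i,\Gamma)\ge1/(CK)$. The constant $C$ here will be enlarged a bounded number of times.

\begin{Lem}\label{Linear}
Let $x_{i+1}=F(x_i+k_i)$ and $x'_{i+1}=F(x'_i+k'_i)$, where $|k_i|$, $|k'_i|$ and $|x_0'-x_0|$ are at most $\delta\le K^{-20}$. If $(x_i)$ is tame, then so is $(x_i')$, and
\begin{gather*}
|x'_i-x_i|\le K^3\delta,\qquad \|A'_{i,j}-A_{i,j}\|\le K^8\delta,\\
x'_p-x_p=A_{0,p}(x'_0-x_0)+\sum_{i<p}A_{i,p}(k'_i-k_i)+O(K^{10}\delta^2).
\end{gather*}
\end{Lem}

\begin{proof}
The differences $v_i=x'_i-x_i$ satisfy
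\[
v_{i+1}=DF(x_i)(v_i+k'_i-k_i)+O\big(K(|v_i|+\delta)^2\big).
\]
Induction gives $|v_i|\le CK^2\delta$, and then the last formula. Corresponding factors of $A_{i,j}$ and $A'_{i,j}$ differ by $O(K^3\delta)$. Telescoping, with induction on $j-i$, gives the bound on the products.
\end{proof}

The next statement is Yomdin's lemma \cite{Y} for curves. Call a curve $[0,1]\to\R^d$ \emph{$r$-bounded} if its derivatives of orders $1,\dots,r$ have norm at most $1$.

\begin{Lem}\label{Yomdin}
Let $\sigma$ be $r$-bounded, and let the derivatives of $\phi$ of orders $1,\dots,r$ be bounded by $B\ge1$ along $\sigma$. Then $\{|\phi\sigma|\le1\}$ is covered by at most $C_rB^{1/r}$ intervals on each of which $\phi\sigma$, reparametrized affinely, is $r$-bounded.
\end{Lem}

\begin{proof}
Cut $[0,1]$ into $C_rB^{1/r}$ intervals on which the reparametrized curve is within $1$, in the $C^r$ norm, of a polynomial $P$ of degree less than $r$. The set $\{|P|\le2\}$ has at most $r$ components. On each of them, after reparametrization, Markov's inequality bounds the derivatives by $C_r$. Subdivide once more.
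\end{proof}

\subsection{Generic maps and smoothing}
The set $\D^\infty$ is $C^1$ dense in $\D^1$, by \cite{Av} in the volume setting and by \cite{Z} in the symplectic setting. We also use the following dichotomy.

\begin{Thm}[{\cite[Theorem B]{ACW}}]\label{ACW}
For a $C^1$ generic volume-preserving diffeomorphism, either all exponents vanish almost everywhere, or the map is ergodic and has no zero exponent almost everywhere.
\end{Thm}

A generic volume-preserving map also has only countably many periodic points \cite{R}. In Section \ref{last}, \emph{generic} means having both properties.

\section{The proof of Theorem \ref{Holder}}

The proof rests on two propositions. For a large integer $n$, put $K=n^{21d+6}$. Let $h_1,h_2$ be independent noises, both with $w=n^{-5}$, and with
\[
\gamma_1=K^{-30},\quad s_1=\gamma_1^3,\quad\theta_1=0;\qquad
\gamma_2=s_1^2,\quad s_2=n^{-20}\gamma_2,\quad\theta_2=\gamma_2^2 .
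\]

\begin{Prop}\label{Rec}
Let $F\in\D^2$ and $H\in\D^1$ be $L$-Lipschitz, with $\|F\|_{C^2}\le K$ and $d_{C^0}(H,\id)\le s_2^2$. For large $n$, the map $g=Fh_1h_2H$ satisfies
\begin{equation}\label{norec}
\PP\big(d(x_i,x_j)\le n\gamma_2\text{ for some }0\le i<j\le n\big)\le Cn^{-2}.
\end{equation}
Moreover, if $k$ divides $k'$ and $k'\le n$, then
\begin{equation}\label{add}
\Lambda^k-\Lambda^{k'}\le C(\log n)/k .
\end{equation}
\end{Prop}

\begin{proof}
By \eqref{norec}, a given time is fresh for $h_2$ in $[0,n]$ with probability $1-O(n^{-2})$. So \eqref{add} follows from \eqref{tele} and Lemma \ref{Fresh}(b).

To prove \eqref{norec}, take a close pair with $j$ minimal. Then no two of $Hx_i,\dots,Hx_{j-1}$ lie in the same cell of $h_2$. By stationarity and Lemma \ref{Fresh}(a), it is enough to show that the chain associated with $h_2$ satisfies
\begin{equation}\label{loop}
\PP\big(d(x_p,x_0)\le n\gamma_2\big)\le Cn^{-4}\qquad(1\le p\le n).
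\end{equation}
Discarding an event of probability $O(nw)=O(n^{-4})$, assume that each $x_i$ is at distance at least $1/K$ from $\Gamma$ and that each $Hx_i$ lies in a core of $h_2$. Put $F_1=Fh_1$. By \eqref{size}, $\|F_1\|_{C^2}\le2K$ and $\|DF_1-DF\|\le K^{-50}$. Let $A_{i,u}$ denote the products of $DF_1$ along the chain.

\medskip
{\bf Case 1: $\|A_{i,u}\|\le K$ for all $i<u<p$.} The chain is tame for $F_1$, hence for $F$. By Lemma \ref{Linear}, the orbit $F^ix_0$, $i\le p$, is tame and stays within $K^{-80}$ of the chain. We discard two sets of initial points.

The first consists of the $x_0$ for which some $F^ix_0$ lies within $w\gamma_1$ of the complement of the cores of $h_1$. Its volume is $O(nw)$.

The second consists of the $x_0$ for which there is $0<v<p$ such that the $F$-orbit is tame up to time $v$, the point $F^vx_0$ lies in the $h_1$-cell of $x_0$, and $\|DF^v(x_0)-I\|>1/10$. Fix $v$, and take a cube of side $K^{-21}$ containing such a point. By Lemma \ref{Linear}, some entry of $DF^v-I$ has modulus at least $1/(20d)$ throughout the cube. Integrating along the corresponding coordinate, we see that $|F^vx-x|\le C\gamma_1$ holds on a proportion $O(\gamma_1K^{21})$ of the cube. So the second set has volume $O(nK^{-9})$.

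Fix $x_0$ outside these sets. Let $Q_i$ be the $h_1$-cell of $F^ix_0$, and let $t_Q$ denote the translation parameters of $h_1$. Then $x_{i+1}=F(x_i+s_1t_{Q_i}+O(s_1^2))$. Condition on all $t_Q$ except $t=t_{Q_0}$. Lemma \ref{Linear} gives
\[
x_p=y+s_1DF^p(x_0)\,S\,t+O(K^{10}s_1^2),\qquad
S=\sum_{0\le v<p,\ Q_v=Q_0}DF^v(x_0)^{-1},
\]
where $y$ is fixed. Each term of $S$ is within $1/9$ of $I$, so $|\det S|\ge c$. Since $|\det DF^p|=1$ and $n\gamma_2\le K^{10}s_1^2$, the event in \eqref{loop} confines $t$ to a fixed set of measure $O((K^{10}s_1)^d)$. This is $O(n^{-4})$.

\medskip
{\bf Case 2: $\|A_{i,u}\|>K$ for some $i<u<p$.} If $u-i$ is minimal, then $x_i,\dots,x_u$ is tame for $F_1$. Fix $i$ and $u$. Condition on $x_0$, on $h_1$, and on all parameters of the chain except the translation parameters $t_i$ and $t_u$. Let $\Xi$ be the set of values of $t_i$ for which $x_i,\dots,x_u$ is tame, the points $Hx_i,\dots,Hx_u$ lie in cores, and $\|A_{i,u}\|>K$.

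For $t_i\in\Xi$ we have $x_{v+1}=F_1(x_v+s_2t_v+O(s_2^2))$ for $i\le v\le u$. So for $t,t^*\in\Xi$, Lemma \ref{Linear} gives
\[
x_u(t)-x_u(t^*)=s_2A_{i,u}(t^*)\,(t-t^*)+O(s_2).
\]
Consequently, for any ball of radius $Cs_2$, the probability that $t_i\in\Xi$ and $x_u$ lies in the ball is $O(1/K)$. Given $x_u$, the point $z=h_{\xi_u}(Hx_u)$ has density at most $s_2^{-d}$ and lies within $Cs_2$ of $x_u$. The law of $z$, restricted to the event $t_i\in\Xi$, therefore has density $O(s_2^{-d}/K)$.

The point $x_p$ is the image of $z$ under a fixed volume-preserving map. Summing over $i$ and $u$, we find that this case contributes at most $Cn^2(n\gamma_2/s_2)^d/K=Cn^{-4}$ to \eqref{loop}.
\end{proof}

\begin{Prop}\label{Smooth}
There are $r_0\in\mathbb N$ and $c_1\in(0,1/4)$, depending only on $d$, with the following property. Let $n$ be a power of $4$, large in terms of $M$ and $L$. Let $\mathcal F\subset\D^\infty$ be a $C^\infty$ bounded family of $L$-Lipschitz maps with $\|F\|_{C^{r_0}}\le e^{n^{1/4}}$. Then there is a random $H\in\D^\infty$, with $\|H-\id\|_{C^2}\le e^{-n^{1/4}}$, such that $g=FH$ satisfies, for every $F\in\mathcal F$,
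\[
\Lambda^n-\Lambda^\infty\le\Lambda^{\sqrt n}-\Lambda^n+n^{-c_1}.
\]
\end{Prop}

\begin{proof}
Let $r(\ell)\ge r_0\geq2$ be a nondecreasing integer function tending to infinity, to be chosen in Step 4. For integers $\ell\ge\sqrt n$, take independent noises $\tilde h_\ell$ with
\[
\gamma=w=e^{-\ell},\qquad s=\theta=e^{-3r(\ell)\ell}.
\]
By \eqref{size}, $\|\tilde h_\ell-\id\|_{C^r}\le C_re^{-\ell}$ when $r\le r(\ell)$. So $H=\tilde h_{\sqrt n}\tilde h_{\sqrt n+1}\cdots$ converges in $C^\infty$ and has the required size. Doubling $L$, we may assume that $g$ is $L$-Lipschitz. Note that if no other point of an orbit segment is within $e^{-\ell}/2$ of $x_u$, then $u$ is fresh for $\tilde h_{2\ell}$, apart from an event of probability $O(e^{-2\ell})$.

Let $r\ge r_0$, and let $N\ge\sqrt n$ be a power of $2$ such that
\begin{equation}\label{epoch}
r(N^4)\le r+1,\qquad\|g\|_{C^r}\le e^N,\qquad N\text{ is large in terms of }r,M,L.
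\end{equation}
Put $\zeta=1/(15\log_2(10r))$. In Steps 1--3 we fix powers of two $k,k'$ with $N^2\le k\le k'\le N^4$ and $k'\le k^{1+\zeta}$. Set
\[
\ell=C_1N,\qquad T=\lceil k^{1-\zeta}\rceil,\qquad b=\lceil3\zeta\log_2k\rceil,\qquad\ell_*=(10r)^b\ell,
\]
where the integer $C_1$ depends only on $L$. Then $r\ell_*\le k^{3/4}$. Call a time $i$ \emph{stale} if $d(x_i,x_j)\le e^{-\ell_*}$ for some $j$ with $0<|i-j|\le k'$. Call it a \emph{repeat} if $d(x_i,x_{i-v})\le8e^{-\ell}$ for some $1\le v\le T$.

\medskip
{\bf Step 1: most stale times are repeats.} Apply Lemma \ref{Fresh}(c) to $\tilde h_{2\ell'}$ for $\ell'=\ell,10r\ell,\dots,(10r)^{b-1}\ell$. Outside an event of probability $O(k'^2be^{-\ell})$, the following holds for all these $\ell'$ and all $-k'\le i<j\le2k'$. If $d(x_i,x_j)\le e^{-10r\ell'}$, then some $x_v$ with $i<v<j$ is within $e^{-\ell'}/2$ of $x_i$, and hence within $e^{-\ell'}$ of both $x_i$ and $x_j$.

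Iterate this splitting $b$ times. For every stale $i\in[0,k')$, the ball $B(x_i,2e^{-\ell})$ is then visited at least $2^b$ times during $[-k',2k']$. Choose a maximal family of these balls with centers more than $4e^{-\ell}$ apart. The balls are disjoint, so there are $O(k'2^{-b})$ of them. Assign each stale time to a center within distance $4e^{-\ell}$. Among the times assigned to one center, at most $k'/T+1$ are not repeats. By stationarity,
\begin{equation}\label{stale}
\PP(0\text{ is stale and not a repeat})\le Ck'/(T2^b)+Ck'^2be^{-\ell}\le Ck^{-\zeta}.
\end{equation}

\medskip
{\bf Step 2: repetitive orbits grow slowly.} Fix $g$ and a positive multiple $p\le k$ of $N$. Divide $[0,p)$ into blocks of length $N$. A block is \emph{old} if its initial time is a repeat and is at least $T$. Otherwise it is \emph{new}. Let $\nu_p$ be the number of new blocks, and put
\[
W_p=a_1(0,p)-\frac1r\sum_{0\le i<p/N}a_1(iN,iN+N).
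\]
We claim that
\begin{equation}\label{coding}
\int\exp\big(W_p-(d+1)\ell\nu_p\big)\,dm\le(C_rT)^{p/N}.
\end{equation}

Code an old block by its offset $v\le T$. Code a new block by a point of a fixed $e^{-\ell}$-net that lies within $e^{-\ell}$ of its initial point. The sum of $e^{-(d+1)\ell\nu_p}$ over all codes is at most $(T+Ce^{-\ell})^{p/N}$. So it suffices to bound the integral of $e^{W_p}$ over each code class by $C_r^{p/N}$.

Let $x,x^*$ have the same code. At a time $j$ of a new block, $d(x_j,x_j^*)\le2L^Ne^{-\ell}$. At a time $j$ of an old block, $d(x_j,x_j^*)\le d(x_{j-v},x^*_{j-v})+16L^Ne^{-\ell}$. So the two orbits stay within $\epsilon=16(p+1)L^Ne^{-\ell}$ of each other up to time $p$.

Read $g^N$ in the exponential charts at $x^*_{iN}$ and $x^*_{iN+N}$, magnified by $1/\epsilon$. The derivative of $g^N$ of order $j\le r$ is at most $(C_rNe^NL^N)^j$. If $C_1$ is large, the magnified map therefore has derivatives of orders $2,\dots,r$ bounded by $1$ on the ball of radius $2$. Its first derivative there has norm comparable to $\|Dg^N(x^*_{iN})\|$.

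Apply Lemma \ref{Yomdin} successively, starting from a segment of length $\epsilon$. The part of the segment in the code class has an image under $g^p$ of length at most
\[
\epsilon\prod_iC_r\|Dg^N(x^*_{iN})\|^{1/r}.
\]
Integrate over parallel segments in each of the $d$ coordinate directions. This bounds the integral of $\|Dg^p\|$ over the class by the same product, with a larger $C_r$. Since $\|Dg^N(x_{iN})\|$ and $\|Dg^N(x^*_{iN})\|$ are comparable, \eqref{coding} follows.

\medskip
{\bf Step 3: cutting at fresh times.} Now let $p$ be the first multiple of $N$ in $[0,k)$ that is not stale, with $p=k$ if there is none. By \eqref{stale}, $\E\,\ell\nu_p\le Ck^{1-\zeta}$. Sum \eqref{coding} over the possible values of $p$ and use Jensen's inequality. This gives $\E\,W_p\le Ck^{1-\zeta}$.

By subadditivity,
\[
\sum_{i<p/N}a(iN,iN+N)-a(0,p)\le\sum_{i<k/N}a(iN,iN+N)-a(0,k),
\]
and the right side has expectation $k(\Lambda^N-\Lambda^k)$. Since $a_1\le a\le d^2a_1$, we obtain for $r\ge2d^2$
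\[
\E\,a(0,p)\le\frac{2d^2}r\,k(\Lambda^N-\Lambda^k)+Ck^{1-\zeta}.
\]

Define $u\in[ik,ik+k]$ in the same way as $p$, starting from time $ik$. Then $a(ik,u)$ has the law of $a(0,p)$, and
\[
\Delta(ik,ik+k)\le2a(ik,u)+\Delta(u,ik+k).
\]
If $u=ik+k$, the last term vanishes. Otherwise $u$ is fresh in $[0,k')$ for $\tilde h_{2\ell_*}$, apart from an event of probability $O(ke^{-2\ell_*})$. By Lemma \ref{Fresh}(b), the last term has expectation $O(r\ell_*)=O(k^{3/4})$. Thus \eqref{tele} gives
\[
\Lambda^k-\Lambda^{k'}\le\frac{4d^2}r(\Lambda^N-\Lambda^{N^4})+CN^{-2\zeta}.
\]

\medskip
{\bf Step 4: summation.} One passes from $N^2$ to $N^4$ in at most $3/\zeta$ steps $k\to k'$. Choose $r_0$ so that $12d^2/(r\zeta)\le1/3$ for all $r\ge r_0$. Adding the inequalities of Step 3 and rearranging, we get, under \eqref{epoch},
\begin{equation}\label{half}
\Lambda^{N^2}-\Lambda^{N^4}\le\tfrac12(\Lambda^N-\Lambda^{N^2})+2N^{-\zeta}.
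\end{equation}

We use this for $N=\sqrt n,n,n^2,\dots$. Let $r(\cdot)$ start at $r_0$ and take the value $r$ on $[\ell_r,\ell_{r+1})$. Use the order $r_0$ when $N^4<\ell_{r_0+2}$, and the order $r>r_0$ when $\ell_{r+1}\le N^4<\ell_{r+2}$. For $r_0$, condition \eqref{epoch} holds by hypothesis. For $r>r_0$, once $\ell_r$ is chosen, $\|g\|_{C^r}$ has a bound independent of $F$ and of the later choices. So we can choose $\ell_{r+1}$ so large that \eqref{epoch} holds for the order $r$, and that the errors of this order add up to less than $2^{-r}/n$. Summing \eqref{half} proves the proposition with $c_1=\zeta(r_0)/4$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{Holder}]
Let $\kappa=c_1/10$, and let $n$ be a large power of $4$. Take a third independent noise $h_3$, with
\[
\gamma_3=s_2^3,\qquad w_3=n^{-\kappa},\qquad\theta_3=n^{-3\kappa},\qquad s_3=\theta_3\gamma_3/c_0,
\]
and put $h^{(n)}=h_1h_2h_3$. All parameters are powers of $n$, up to constants, with exponents depending only on $d$. By \eqref{size} there are $\alpha,B>0$, depending only on $d$, such that
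\begin{equation}\label{stage}
\|h^{(n)}-\id\|_{C^{1+2\alpha}}\le n^{-\kappa/2},\qquad
\|h^{(n)}\|_{C^r}\le C_rn^{Br},\qquad d_{C^0}(h^{(n)},\id)\le1/n .
\end{equation}

Consider $g=Fh^{(n)}H$, where $F,H$ are $L$-Lipschitz and independent of $h^{(n)}$, with $\|F\|_{C^2}\le K$ and $d_{C^0}(H,\id)\le\gamma_3$. Proposition \ref{Rec} applies with $h_3H$ in place of $H$. So, with probability $1-o(1)$ as $n\to\infty$, the first $\sqrt n$ steps of the orbit agree with the chain associated with $h_3$. With probability $1-O(w_3)$, at least half of these steps fall in cores.

By the lower bound in \eqref{law}, a step in a core can be generated by tossing a coin of bias $2^{-d}$ and, on success, choosing $z$ and $R$ independently, with $R$ distributed as $R_{\theta_3}$. Condition on everything except the matrices $R$ at the successes. They remain independent, and with probability $1-o(1)$ there are at least $c\sqrt n$ of them. Lemma \ref{Matrices}(b) shows that, with probability $1-o(1)$,
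\[
\lambda_j^{\sqrt n}-\lambda_{j+1}^{\sqrt n}\ge cn^{-6\kappa}\qquad\text{for all }j<d.
\]
These differences are always nonnegative. Apply \eqref{compare} to the invariant sets $Z_j=\{\lambda_j=\lambda_{j+1}\}$ and average over $g$. We get
\begin{equation}\label{simple}
\E\,m(Z_j)\le o(1)+Cn^{6\kappa}(\Lambda^{\sqrt n}-\Lambda^\infty).
\end{equation}

(a) Let $n_{i+1}=n_i^Q$, with $Q$ a large integer and $n_0$ a large power of $4$. Take independent factors and put
\[
g=f\,h^{(n_0)}h^{(n_1)}h^{(n_2)}\cdots .
\]
By \eqref{stage}, the partial products converge uniformly and are bounded in $C^{1+2\alpha}$. So they converge in $C^{1+\alpha}$, and $g\in\D^{1+\alpha}$ tends to $f$ in that topology as $n_0\to\infty$.

If $Q$ is large, then for every $i$ the products to the left and to the right of $h^{(n_i)}$ satisfy the hypotheses on $F$ and $H$ above. Inequality \eqref{add}, with $n=n_{i+1}$, gives
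\[
\Lambda^{\sqrt{n_i}}-\Lambda^{\sqrt{n_{i+1}}}\le CQ(\log n_i)/\sqrt{n_i}.
\]
Summing, $\Lambda^{\sqrt{n_i}}-\Lambda^\infty=o(n_i^{-6\kappa})$. Letting $i\to\infty$ in \eqref{simple} yields $\E\,m(Z_j)=0$. So almost every $g$ has simple spectrum almost everywhere.

(b) Let $g=fh^{(n)}H$, where $H$ is given by Proposition \ref{Smooth} for the family of all realizations of $fh^{(n)}$. By that proposition and \eqref{add},
\[
\Lambda^{\sqrt n}-\Lambda^\infty\le2(\Lambda^{\sqrt n}-\Lambda^n)+n^{-c_1}=o(n^{-6\kappa}).
\]
By \eqref{simple}, for large $n$ some realization satisfies $\sum_jm(Z_j)<\varepsilon$.
\end{proof}

\section{The proof of Theorem \ref{Main}}\label{last}

In the symplectic setting, Theorem \ref{Main} follows from Theorem \ref{Holder} and smoothing. From now on we consider volume-preserving maps in a fixed $C^1$ bounded set. A perturbation may merge invariant sets and average their exponents. We therefore arrange the same number of positive exponents almost everywhere.

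Let $\mu_g$ be the law of the sequence $(x_i,A_i)_{i\in\mathbb Z}$, where $x_i=g^ix_0$ and $A_i=Dg(x_i)$. It depends continuously on $g\in\D^1$. A \emph{model} is a weak limit of such laws. We fix a metric for the weak topology, and let $\mathcal L(f,\eta)$ be the closure of $\{\mu_g:d_{C^1}(g,f)<\eta\}$.

Models are shift invariant, so they have exponents and satisfy \eqref{compare}. On models, $\Lambda^n$ is continuous and $\Lambda^\infty$ is upper semicontinuous. A model is \emph{over $f$} if $x_{i+1}=f(x_i)$ almost surely. It has \emph{index $\iota$} if $\lambda_\iota>0>\lambda_{\iota+1}$ almost surely.

\begin{Lem}\label{Criterion}
Let $\mu$ be a model of index $\iota$ and let $\varepsilon>0$. There are $\delta>0$ and a neighborhood $\mathcal V$ of $\mu$ such that every model $\nu\in\mathcal V$ with $\Lambda^\infty(\nu)>\Lambda^\infty(\mu)-\delta$ satisfies $\lambda_\iota>0>\lambda_{\iota+1}$ with probability greater than $1-\varepsilon$.
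\end{Lem}

\begin{proof}
Put $u^n=\min(\lambda^n_\iota,-\lambda^n_{\iota+1})$. Its limit is positive $\mu$-almost surely. So we can choose $\rho>0$, and then $n$, such that with $\delta=\rho\varepsilon/8$,
\[
\int(\rho-u^n)^+d\mu<\delta,\qquad\Lambda^n(\mu)<\Lambda^\infty(\mu)+\delta .
\]
Let $\mathcal V$ be the set of $\nu$ with $\int(\rho-u^n)^+d\nu<\delta$ and $\Lambda^n(\nu)<\Lambda^\infty(\mu)+\delta$. If $Z$ is $\{\lambda_\iota\le0\}$ or $\{\lambda_{\iota+1}\ge0\}$, then \eqref{compare} gives $\rho\nu(Z)-\delta\le\int_Zu^nd\nu\le2\delta$. Hence $\nu(Z)\le3\varepsilon/8$.
\end{proof}

To \emph{insert} a random matrix in a model means to multiply each $A_i$ on the right by a copy of it, independently for different $i$.

\begin{Lem}\label{Realize}
Let $f$ be generic and let $\mu\in\mathcal L(f,\eta)$ be a model over $f$. Let $X_1,\dots,X_k$ be measurable functions of the sequence, with values in the matrices of square zero and rank at most one, and with $\sum\|X_l\|\le\theta\le1$. Let the $\tau_l$ be independent and uniform in $[-1,1]$, and let $\beta\in(0,1]$. At each time insert, with probability $\beta$, the matrix $\prod(I+\tau_lX_l)$, with $X_l$ evaluated at the shifted sequence. The result is a model over $f$ in $\mathcal L(f,\eta+C\theta)$.
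\end{Lem}

\begin{proof}
The set $\mathcal L(f,\eta+C\theta)$ is closed. So we may assume that $X=(X_l)$ takes finitely many values, depends on finitely many coordinates, and is continuous $\mu$-almost everywhere. Choose $g$ within $\eta$ of $f$ with $\mu_g$ close to $\mu$. Then $X$ defines a function on $M$. Approximate it in measure by a function that is constant on the cubes of a fine grid.

In a cube, write $X_ly=\langle e,y\rangle v$ with $|e|=1$ and $v\perp e$. Let $\chi$ be a cutoff, with values in $[0,1]$, equal to $1$ on most of the cube. Let $\psi$ be smooth and $1$-periodic, with $|\psi''|\le1$ and with the distribution of $\psi''$ close to uniform on $[-1,1]$. For small $\delta>0$ and a phase $\omega$, put
\[
S(y)=\delta^2\chi(y)\,\psi\big(\langle e,y\rangle/\delta+\omega\big).
\]
The field $(\partial_eS)v-(\partial_vS)e$ is divergence free, and its $e$-component is $O(\delta^2)$. Its time one map moves points by $O(\delta)$ and has derivative
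\[
I+\chi(y)\,\psi''\big(\langle e,y\rangle/\delta+\omega\big)X_l+O(\delta).
\]
Compose these maps over $l$, with independent uniform phases, and switch on each cube independently with probability $\beta$. Call the result $h$. For small $\delta$ we have $d_{C^1}(gh,g)\le C\theta$.

Fix a finite time interval. Since $f$ is almost everywhere aperiodic, the iterates of two independent points during this interval lie in distinct cubes with probability close to $1$. Therefore the $\mu_{gh}$-integral of a continuous function of finitely many coordinates has mean close to the required value, and small variance. Given finitely many such functions, some realization of $h$ approximates all the required values.
\end{proof}

\begin{Lem}\label{Create}
Let $f$ be generic, with all exponents zero almost everywhere, and let $\eta>0$. By two insertions as in Lemma \ref{Realize}, one obtains from $\mu_f$ a model in $\mathcal L(f,\eta)$ of index $\iota=\lfloor d/2\rfloor$.
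\end{Lem}

\begin{proof}
Fix a small $\theta>0$, and then $\rho>0$ much smaller than $\theta^2$. On each ergodic component the top exponent is upper semicontinuous in the cocycle, and the exponents add up to zero. So there is a measurable invariant function $\theta'(x)\in(0,\theta]$ such that, after inserting $R_{\theta'}$, all exponents have modulus at most $\rho$. By Lemma \ref{Matrices}(b) they are distinct. In particular $\lambda_d<0$.

In this model let $V_j$ be the sum of the first $j$ Oseledets lines. For each $i\le\iota$, insert an independent two-dimensional $R_\theta$ acting on the plane $V_{2i}\cap V_{2i-2}^\perp$, extended by the identity on its orthogonal complement. The spaces $V_{2i}$ remain invariant, so the new exponents are those of the successive quotients.

On $V_{2i}/V_{2i-2}$ the sum of the two exponents is unchanged, and has modulus at most $2\rho$. Their difference is at least $c\theta^2>2\rho$, by Lemma \ref{Matrices}(b) in dimension two. So one is positive and the other negative. If $d$ is odd, the remaining exponent is $\lambda_d<0$.
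\end{proof}

We also need a way to preserve growth that is already present at finite times. For $0<\beta<1$ put
\[
\Lambda_\beta=\sum_{t\ge1}\beta^2t(1-\beta)^{t-1}\Lambda^t .
\]
The weights add up to $1$. So $\Lambda_\beta$ is continuous on models and $\Lambda_\beta\ge\Lambda^\infty$. Let $\nu$ be obtained from $\mu_f$ by inserting $R_\theta$ with probability $\beta$. Cut the product at the insertions. Gaps of length $t$ have frequency $\beta^2(1-\beta)^{t-1}$, and by Lemma \ref{Matrices}(a) each cut costs $O(\log(1/\theta))$ in expectation. Hence
\begin{equation}\label{sparse}
\Lambda^\infty(\nu)\ge\Lambda_\beta(\mu_f)-C\beta\log(1/\theta).
\end{equation}

\begin{proof}[The proof of Theorem \ref{Main}(a)]
Let $\mathcal B$ be an open ball in $\D^1$. By Theorem \ref{ACW}, we may assume that every generic map in $\mathcal B$ has all exponents zero almost everywhere. Put $\iota=\lfloor d/2\rfloor$.

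\medskip
{\bf Claim.} \emph{Let $\mu$ be a model of index $\iota$ and let $\eta>0$. If $f\in\mathcal B$ is generic and $\mu_f$ is close enough to $\mu$, then $\mathcal L(f,\eta)$ contains a model $\mu'$ of index $\iota$, within $\eta$ of $\mu$, with $\Lambda^\infty(\mu')>\Lambda^\infty(\mu)-\eta$.}

\medskip
Take $\varepsilon$ much smaller than $\eta$, and let $\delta\le\varepsilon$ and $\mathcal V$ be given by Lemma \ref{Criterion}. Choose $\theta$ small, then $\beta$ small, and then $\mu_f$ close to $\mu$. The model $\nu$ in \eqref{sparse} then lies in $\mathcal V$ and satisfies $\Lambda^\infty(\nu)>\Lambda^\infty(\mu)-\delta$.

The exponents of $\nu$ are invariant functions for the product of $f$ with a Bernoulli shift, so they depend only on $x_0$. Thus $\lambda_\iota>0>\lambda_{\iota+1}$ outside an $f$-invariant set $Z$ with $m(Z)<\varepsilon$. Perform the insertion defining $\nu$ only outside $Z$. Over $Z$, perform the insertions of Lemma \ref{Create}, with small amplitudes. The resulting model $\mu'$ has index $\iota$ and lies in $\mathcal L(f,\eta)$ by Lemma \ref{Realize}. It is close to $\mu_f$, and $\Lambda^\infty(\mu')\ge\Lambda^\infty(\nu)-C\varepsilon$. This proves the claim.

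\medskip
Start with a generic $f_0\in\mathcal B$, a small $\eta_0$, and a model $\mu_1\in\mathcal L(f_0,\eta_0)$ given by Lemma \ref{Create}. Suppose that $\mu_k\in\mathcal L(f_{k-1},\eta_{k-1})$ has index $\iota$. Let $\delta_k,\mathcal V_k$ be given by Lemma \ref{Criterion} for $\mu_k$ and $\varepsilon=1/k$. Choose $\eta_k$ small. Then choose a generic $f_k$ within $\eta_{k-1}$ of $f_{k-1}$, whose law is within $\eta_k$ of $\mu_k$ and close enough for the claim to apply with $\eta=\eta_k$. The claim provides $\mu_{k+1}$.

If the $\eta_k$ decrease fast enough, then $f_k$ converges to some $g\in\mathcal B$, and $\mu_g=\lim\mu_i$ lies in every $\mathcal V_k$. Moreover, by upper semicontinuity,
\[
\Lambda^\infty(\mu_g)\ge\limsup_i\Lambda^\infty(\mu_i)>\Lambda^\infty(\mu_k)-\delta_k\qquad\text{for every }k.
\]
By Lemma \ref{Criterion}, $g$ satisfies $\lambda_\iota>0>\lambda_{\iota+1}$ almost everywhere.
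\end{proof}

\begin{proof}[The proof of Theorem \ref{Main}(b)]
By Theorem \ref{ACW} and Lemma \ref{Create}, we may assume that $f$ is generic and that, for a given $\eta>0$, the set $\mathcal L(f,\eta)$ contains a model $\mu$ of some index $\iota$. By smoothing, $\mu$ is a limit of laws $\mu_F$ with $F\in\D^\infty$ within $\eta$ of $f$. Let $\delta,\mathcal V$ be given by Lemma \ref{Criterion}. Shrink $\mathcal V$ so that, for some power of two $n_0$,
\begin{equation}\label{upper}
\Lambda^{n_0}<\Lambda^\infty(\mu)+\delta/4\quad\text{on }\mathcal V .
\end{equation}

We choose successively $w$, $\theta$ and $\beta$ small, then $F$ with $\mu_F$ close to $\mu$, and finally a large power $n$ of $4$. Let $h_1,h_2$ be as in Proposition \ref{Rec}. Let $h$ be the noise with the chosen $w,\theta$ and with $\gamma=s_2^3$, $s=\theta\gamma/c_0$, in which each cell is switched on independently with probability $\beta$. Put
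\[
g=Fh_1h_2hH,
\]
where $H$ is given by Proposition \ref{Smooth} for the family of all realizations of $Fh_1h_2h$.

As $n\to\infty$, the maps $h_1,h_2,H$ tend to the identity in $C^1$. The map $h$ tends to the identity in $C^0$, and its $C^1$ size is $O(\theta/w^2)$. So, with our order of choices, every realization satisfies $d_{C^1}(g,F)<\eta$ and $\mu_g\in\mathcal V$.

By \eqref{norec} and the coupling of Lemma \ref{Fresh}(a), we may compute $\Lambda^n$, up to $O(n^{-2})$, for the chain associated with $h$. Each step of this chain is switched on independently with probability $\beta$. Condition on the set of these steps; each $x_i$ still has law $m$. Let $u$ and $v=u+t$ be consecutive such steps. Lemma \ref{Fresh}(b), and the bound $\Delta(u,v)\le Ct$ outside the cores, give
\[
\E\,\Delta(u,v)\le C\log(1/\theta)+Cwt.
\]
For each fixed $t$ and large $n$ we also have $\E\,a(u,v)\ge t\Lambda^t(\mu_F)-C$. Summing over the gaps as in \eqref{sparse}, we obtain
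\[
\liminf_{n\to\infty}\Lambda^n\ge\Lambda_\beta(\mu_F)-C\beta\log(1/\theta)-Cw>\Lambda^\infty(\mu)-\delta/4 .
\]

Since $\Lambda^{\sqrt n}\le\Lambda^{n_0}$, Proposition \ref{Smooth} and \eqref{upper} give, for large $n$,
\[
\Lambda^\infty\ge2\Lambda^n-\Lambda^{\sqrt n}-n^{-c_1}>\Lambda^\infty(\mu)-\delta .
\]
So some realization $g\in\D^\infty$ satisfies $\Lambda^\infty(\mu_g)>\Lambda^\infty(\mu)-\delta$. By Lemma \ref{Criterion}, it has no zero exponent on a set of volume greater than $1-\varepsilon$.
\end{proof}

\end{document}
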